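# Finite flag-transitive generalized hexagons and octagons are classical

Claude

*Autonomous unpublished manuscript*

**Abstract.** We prove that every finite thick generalized hexagon or octagon with a flag-transitive automorphism group is classical. No primitivity is assumed. The proof uses the classification of finite simple groups.

## 1. Introduction

The classification of finite flag-transitive generalized polygons is Problem 7 in Van Maldeghem's list of open problems [23, Appendix E]. We solve it for hexagons and octagons.

**Theorem.** *Let Γ be a finite thick generalized hexagon or octagon with a flag-transitive automorphism group G. Then, up to duality, Γ is the classical polygon of $G_2(q)$, ${}^3D_4(q)$ or ${}^2F_4(q)$.*

By Seitz's theorem [20], $G$ then contains $G_2(q)'$, ${}^3D_4(q)$ or ${}^2F_4(q)'$.

**Previous results.** Buekenhout and Van Maldeghem classified the distance-transitive polygons [6], and the point-transitive actions of ATLAS groups on hexagons and octagons [5]. Schneider and Van Maldeghem [19] showed that a flag-transitive group of a hexagon or octagon which is primitive on points and on lines is almost simple of Lie type. Bamberg, Glasby, Popiel, Praeger and Schneider [1] reached this conclusion from point-primitivity alone. Within the point-primitive case, Morgan and Popiel [17] settled the Suzuki and Ree groups, and Glasby, Pierro and Praeger [12] obtained partial results for linear groups. The classification remained open even under the hypotheses of [19]. For quadrangles, Burness, Feng and Lu [7] recently classified the flag-transitive examples that are primitive on points and lines.

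**Method.** We combine Benson's trace method [2, 18] with the Brauer construction for permutation modules. This gives an exact equation for the fixed structure of an involution, and shows that every involution of any finite thick hexagon or octagon fixes a flag. We then compare the characteristic of a group of Lie type with the parameters of the polygon. Related character methods appear for quadrangles in Feng [10]. The use of involution class sizes follows Kantor [15] and Gill [11] on projective planes.

## 2. Notation and quoted results

We identify a polygon with its incidence graph, so flags are edges. Automorphisms preserve the two types of vertices.

Let Γ be a finite thick $n$-gon of order $(s,t)$, with $n\in\{6,8\}$, points $\mathcal P$, lines $\mathcal L$ and flags $\mathcal F$. Put $u=\sqrt{st}$ and $\theta=(s+1)(t+1)$. Let $\mathcal W=\{\pm u\}$ if $n=6$, and $\mathcal W=\{0,\pm\sqrt2\,u\}$ if $n=8$. For $w\in\mathcal W$ put
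$$\mu_w=s+t-w,\qquad \Phi_w=\theta-\mu_w=st+w+1,\qquad \Phi=\prod_w\Phi_w .$$
For (P1)–(P4), see [23, Chapter 1 and §4.4] and [21].

**(P1)** The elements of $\mathcal W$ are integers, and $|\mathcal P|=(s+1)\Phi$, $|\mathcal L|=(t+1)\Phi$, $|\mathcal F|=\theta\Phi$. If $M$ is the incidence matrix, then $X=MM^{\mathsf T}$ has eigenvalues $\theta$ (simple), the $\mu_w$, and $0$. If $n=6$, then $s\le t^3$ and $t\le s^3$.

**(P2)** A non-thick weak polygon is ordinary, or is a uniform subdivision of a thick polygon of smaller gonality (digons and multiple edges included). Subdividing each edge in two gives a *double*. A non-thick weak hexagon is the double of a projective plane or a *grid*. A grid is $K_{a,b}$ with each edge subdivided in three; it has $a$ *branch points* and $b$ *branch lines*. A grid in Γ is *full* if $(a,b)=(s+1,t+1)$.

**(P3)** A proper weak subhexagon of order $(s',t')$ satisfies $(s't')^2\le st$. A proper weak suboctagon of order $(s,t')$ satisfies $t'=1$ and $s\le t$.

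**(P4)** The fixed subgraph $\mathrm{Fix}(H)$ of a group $H$ contains the geodesic between any two of its vertices at distance less than $n$. If it contains a flag, it is a weak subpolygon or a tree of diameter at most $n$. If $H$ is an $r$-group, its valencies are congruent modulo $r$ to those of Γ.

**(P5)** Hexagons with $\min(s,t)=2$ are classical [9]. A flag-transitive group of a classical hexagon or octagon is almost simple with the natural socle [20]. Almost simple ATLAS groups act point-transitively only on classical hexagons and octagons [5].

**(P6)** A flag-transitive group of a projective plane of order $k$ either contains $\mathrm{PSL}_3(k)$, the plane being Desarguesian, or is a Frobenius group of odd order $(k^2+k+1)(k+1)$ with $k^2+k+1$ prime [15].

The $\Phi_w$ are pairwise coprime and coprime to $2st$. The $\mu_w$ are distinct modulo every prime not dividing $2st$. For $n=8$ we have $st\ge8$, and hence
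$$\Phi/\Phi_w\ge(u^2+1)(u^2-\sqrt2u+1)\ge\tfrac5{13}(st+1)\Phi_w. \tag{1}$$

The next lemma extends an observation in [19].

**Lemma 2.1.** *Let $G\le\operatorname{Aut}\Gamma$, and let $x\ne y$ be points on a line $L$.*

(a) *A nonempty word of length less than $2n$, with letters alternately in $G_x\setminus G_L$ and $G_L\setminus G_x$, is nontrivial.*

(b) *A nonempty word of length less than $n$, with letters alternately in $G_x\setminus G_L$ and $G_y\setminus G_L$, is nontrivial.*

(c) *If $H\le G_x$, $H'\le G_y$ and $HH'=H'H$, then $H$ or $H'$ fixes $L$.*

*Proof.* A relation as in (a) or (b) gives a cycle of length less than $2n$. In (c), suppose that $g\in H$ and $h\in H'$ move $L$. The path $y,L,x,L^g,y^g,L^{hg},x^{hg}$ shows that $d(y,x^{hg})=6$. But $x^{hg}\in x^{H'}$, so this distance is 2. ∎

## 3. Traces and involutions

Let $\chi_w$ be the integer-valued character of $\operatorname{Aut}\Gamma$ on the $\mu_w$-eigenspace of $X$. The $\theta$-eigenspace affords the trivial character.

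**Lemma 3.1.** *Let $g$ be an $r$-element, with $r$ prime, and let $0\ne c\in\mathbb F_r$. Let $X'$ be the analogue of $X$ for $\mathrm{Fix}(g)$. The trace of $g$ on the sum of the eigenspaces of $X$ with eigenvalue congruent to $c$ equals the algebraic multiplicity of $c$ in $X'\bmod r$. In particular, it is zero if $g$ fixes no flag.*

*Proof.* An idempotent of $\mathbb Z_r[X]$ cuts out these eigenspaces as a direct summand of the permutation lattice $\mathbb Z_r^{\mathcal P}$. The trace of $g$ on such a summand is the dimension of its Brauer quotient at $\langle g\rangle$ (see [4]). The Brauer quotient of $\mathbb Z_r^{\mathcal P}$ has the fixed points as a basis, and $X$ acts on it as $X'$. ∎

The same proof applies to generalized quadrangles.

**Lemma 3.2.** *Let $g$ have odd prime order $r$, fix no vertex, and map no point to a collinear point. Then $\gcd(s,t)=1$ and $r\nmid\gcd(s+1,t+1)$. There are unique $w,w'\in\mathcal W$ with $r\mid\Phi_w$ and $r\mid\mu_{w'}$. Exactly $\Phi_w(\theta+w'-w)>0$ points are moved distance 4.*

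*Proof.* We have $0=\operatorname{tr}(gX)=\theta+\sum_v\mu_v\chi_v(g)\equiv1\pmod{\gcd(s,t)}$. So $s$ and $t$ are coprime, and they are squares if $n=6$.

Suppose that $r$ divides $s+1$ and $t+1$. Then $r\ne3$ if $n=6$, so the $\mu_v$ are nonzero modulo $r$. Lemma 3.1 gives $\operatorname{tr}(gX)=\theta$, a contradiction.

Since $r$ divides $|\mathcal P|$ and $|\mathcal L|$, it therefore divides some $\Phi_w$. Put $c_w=1+\chi_w(g)$, and $c_v=\chi_v(g)$ for $v\ne w$. By Lemma 3.1, $c_v=0$ unless $r\mid\mu_v$. Thus $w'$ exists and $\Phi_w+\mu_{w'}c_{w'}=0$. The required number of points is
$$\operatorname{tr}(gX^2)=\theta^2-\mu_w^2+\mu_{w'}^2c_{w'}=\Phi_w(\theta+\mu_w-\mu_{w'}).\qquad∎$$

**Lemma 3.3.** *Let $G$ be flag-transitive, and let the prime $r$ divide $s+1$ and $\Phi_w$. If an $r$-element $g\in G$ fixes no point, then $\Phi/\Phi_w$ divides $|g^G|$.*

*Proof.* Lemma 3.1 gives $\chi_v(g)=0$ for $v\ne w$. So $\operatorname{tr}(gX(X-\mu_w))=\theta\Phi_w$. Summing over $g^G$ gives an integer combination of the numbers of pairs $(h,x)\in g^G\times\mathcal P$ with $d(x,x^h)=2$ and with $d(x,x^h)=4$. Each pair determines the first flag of the geodesic, so both numbers are multiples of $\theta\Phi$. ∎

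**Proposition 3.4.** *Every involution $z$ of Γ fixes a flag. If $n=6$ and $s,t$ are both even, then $\mathrm{Fix}(z)$ is a tree or is thick. If $n=6$ and $s,t$ are not both even, then $\mathrm{Fix}(z)$ is one of the following:*

- *a tree that is not a star;*
- *a full grid;*
- *a thick subhexagon of order $(s',t')$ with $s'<s$ and $t'<t$;*
- *up to duality, a subhexagon of order $(t^2,1)$, where $s=t^3$ is odd.*

*Proof.* If $s$ and $t$ are even, then $|\mathcal F|$ and all fixed valencies are odd, and the assertions follow. So assume otherwise. Then $\theta$ is even and the $\mu_w$ are odd. By Lemma 3.1, $\sigma=\sum_w\chi_w(z)$ is the multiplicity of 1 in $X'\bmod2$.

Let $z$ fix $f_P$ points, $f_L$ lines and $f_F$ flags. Put
$$\xi=f_P-1-\sigma,\qquad\eta=f_L-1-\sigma,\qquad\zeta=f_F-f_P-f_L+1 .$$
These are the traces of $z$ on $\ker M^{\mathsf T}$, on $\ker M$, and on the cycle space.

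Let $C$ send a flag $(x,L)$ to the sum of the flags $(y,L')$ with $x\ne y\in L$ and $L'\ne L$. It acts as $-t$, $-s$ and $1$ on these three spaces, and as $st$ on the constants. On the two copies of the $\mu_w$-eigenspace, its eigenvalues are the roots $\alpha_w,\bar\alpha_w$ of $\lambda^2+w\lambda+st$. Hence
$$\operatorname{tr}(zC^k)=(st)^k+\sum_w(\alpha_w^k+\bar\alpha_w^k)\chi_w(z)+(-t)^k\xi+(-s)^k\eta+\zeta .$$
This vanishes for $0<k<n/2$, since otherwise there would be a closed non-backtracking walk of length $4k$.

*Octagons.* The equation $\operatorname{tr}(zC^3)+st\operatorname{tr}(zC)=0$ reads
$$(1+st)(s^2t^2+\zeta)=(s+t)(t^2\xi+s^2\eta).\tag{2}$$
By duality let $s$ be even, so that $z$ fixes a point. Suppose that $z$ fixes no line. If $L^z$ were opposite $L$, then $z$ would reverse one of the $s+1$ geodesics between them and fix its midpoint, which is a line. So every line is within distance 3 of a fixed point. This point is unique, because fixed points are mutually opposite. Counting lines gives $f_P=1+s^2t^2$. Also $\sigma=0$, so (2) becomes $0=(s+t)s^2(t^4-1)$, a contradiction.

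*Hexagons.* Taking $k=2$ gives
$$s^2t^2+t^2\xi+s^2\eta+\zeta=st\,\sigma.\tag{3}$$
If no flag is fixed, say $f_P=0$, this reads $(s^2-1)(t^2-1+f_L)=0$. For a star it gives $s^2t^2\le s^2+st+t^2$. Both are false.

For a grid, $a$ and $b$ are even. The matrix $X'$ has eigenvalues $1,\ a+1,\ b+1,\ 0$ with multiplicities $(a-1)(b-1),\ b-1,\ a-1,\ a-1$. Its two remaining eigenvalues have sum $a+b+1$ and product $ab$. So $\sigma=ab$, and (3) becomes
$$(s^2+a-1)(t^2+b-1)=sa\cdot tb .$$
Since $s^2+a-1-sa=(s-1)(s+1-a)\ge0$, and dually, the grid is full.

Finally, let $\mathrm{Fix}(z)$ have order $(s',t')$. Put $v=s't'$ and $\kappa=(v^2+v+1)/(s'^2+v+t'^2)$. The eigenvalues $s'+t'\pm\sqrt v$ have odd product. The standard multiplicities give $\xi=\kappa s'^3$, $\eta=\kappa t'^3$, $\zeta=v^3$ and $\sigma=v+v^2+\kappa v(s'+t')$. Thus
$$(st-v)(st-v^2)+\kappa(ts'-st')(ts'^2-st'^2)=0.$$
If $t'=t$, this gives $(s-s'^2t)+\kappa(st-s'^2)=0$, contrary to (P3). Dually, $s'<s$.

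If $t'=1$, the equation reads $(1+t^2)(s^2+s'^3)=2sts'(1+s')$. Since $s^2+s'^3\ge2ss'^{3/2}$, we get $t\le\sqrt{s'}$. But $s'^2\le st\le t^4$, so $s'=t^2$ and $s=t^3$. ∎

## 4. A minimal counterexample

From now on, Γ is a non-classical flag-transitive hexagon or octagon with as few flags as possible, and $G$ is a flag-transitive group of Γ. By (P5), $s,t\ge3$ if $n=6$.

For a flag $(x,L)$, put $A=G_x$, $B=G_L$ and $D=A\cap B$. Let $A^{[1]}$ and $B^{[1]}$ be the kernels of $A$ and $B$ on the neighbours of $x$ and $L$.

**Proposition 4.1.** *$G$ is almost simple.*

*Proof.* Suppose that $Y\ne1$ is an elementary abelian normal $r$-subgroup. If an element of $Y$ fixed $x$ and moved $L$, then it and a $B$-conjugate would contradict Lemma 2.1(b). The dual holds too, so $Y$ is semiregular on vertices. By Proposition 3.4, $r$ is odd.

If a $Y$-orbit contained collinear points, every line through $x$ would contain another point of $x^Y$. We could then choose $g,h\in Y$ with $x^g,x^h$ on different lines through $x$ and $x^{gh}\ne x$. This gives a quadrangle. So Lemma 3.2 applies, and $|Y|$ divides $\Phi_w$. Counting pairs at distance 4 in a common $Y$-orbit gives
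$$(|Y|-1)(\theta+w'-w)=k\,\theta\,\Phi/\Phi_w$$
for a positive integer $k$. For $n=8$, this implies $\Phi/\Phi_w<2\Phi_w$, contrary to (1).

For $n=6$ we have $u\ge6$. So $2u/\theta<1/4$ and $\Phi_w/\Phi_{-w}<1.4$, whence $k<2|Y|/\Phi_w$. Thus $k=1$ and $|Y|=\Phi_w$, and so $\theta(2w-1)=(w-w')w(w+1)$. This forces $w'=-w$ and $2w-1\mid w+1$, which is impossible.

So the socle is a product $T_1\times\dots\times T_k$ of nonabelian simple groups. Each $T_i$ contains an involution fixing a flag. By duality, we may assume that some element of $T_1$ fixes a point and moves a line through it.

By flag-transitivity and Lemma 2.1(b), each line $L$ has a unique index $i(L)$ such that some element of $T_{i(L)}$ fixes a point of $L$ and moves $L$. For $j\ne i(L)$, Lemma 2.1(a) shows that an element of $T_j$ fixing $L$ fixes all its points. Consequently every index occurs.

Suppose that $k\ge2$. By connectedness and the transitivity of $A$, at most half the lines through a point have index 1. So an involution of $T_1$ fixes a subpolygon of order $(s,t')$ with $t\le2t'+1$. By (P3), $t'=1$ and $s\le t\le3$. This leaves only a hexagon of order $(3,3)$ with a fixed subhexagon of order $(3,1)$, contrary to Proposition 3.4. ∎

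Let $T$ be the socle of $G$, and write $H_T=H\cap T$. By (P5), $T$ is not an ATLAS group. This excludes the sporadic groups, the Tits group, $A_m$ for $m\le13$, $\mathrm L_2(q)$ for $q\le13$, $\mathrm L_3(3)$ and $\mathrm U_3(3)$. Weak closure is always taken with respect to $G$.

**Lemma 4.2.** *Let $W\neq1$ be weakly closed in a Sylow subgroup of $D_T$. Then $N_G(W)$ is flag-transitive on $\mathrm{Fix}(W)$. For any flag-transitive group $\bar G$ of $\mathrm{Fix}(W)$, one of the following holds.*

(a) *$\mathrm{Fix}(W)$ is a star or an ordinary polygon.*

(b) *It is thick and classical, and $\bar G$ is as in (P5).*

(c) *It is the double of a plane, and the collineations in $\bar G$ form a group as in (P6).*

(d) *It is the double of a thick quadrangle, and $O_r(\bar G)=1$ for every odd prime $r$.*

*If $W$ is a 2-group with soluble normalizer, then $\mathrm{Fix}(W)$ is a star, an ordinary hexagon, or the double of a plane of even order.*

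*Proof.* The first assertion is Witt's lemma. The list follows from (P2), (P4) and minimality, apart from the assertion about $O_r(\bar G)$.

In (d), the quadrangle has order $(k,k)$. Let $Y\ne1$ be an abelian normal $r$-subgroup of $\bar G$. If an element of $Y$ fixed a vertex of the quadrangle and moved a neighbour, it would commute with a conjugate doing the reverse, giving a 4-cycle. So $Y$ is semiregular, and $|Y|$ divides $k+1$ or $k^2+1$.

By Lemma 3.1, each nonidentity element of $Y$ maps $(k+1)^2$, respectively $k^2+1$, points to collinear points. The total over $Y$ is a multiple of $(k+1)^2(k^2+1)$, which makes $|Y|$ too large.

For the last assertion, note that $st$ is even for octagons. So $W$ cannot fix just an ordinary octagon, and $k$ is even in (d). A normal 2-group of collineations of the quadrangle then fixes a point, so it is trivial. ∎

## 5. Alternating groups and $\mathrm L_2(q)$

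**Proposition 5.1.** *$T$ is not alternating.*

*Proof.* Let $T=A_m$, with $m\ge14$.

*Step 1: a 3-cycle fixes a vertex.* Otherwise, by the girth, it moves every vertex a distance at least $2n/3$. Lemma 3.2 then gives $n=6$, with $s$ and $t$ squares. So $|\mathcal F|$ is divisible by neither 9 nor 11, and $D$ contains 11-cycles.

The group generated by these is primitive on each nontrivial orbit Δ. As $D$ contains no 3-cycle, Jordan's theorem gives $11\le|\Delta|\le13$. Primitive groups of these degrees without 3-cycles have index divisible by 9 in the symmetric group. Since $\mathrm{Alt}(\Delta)$ is subnormal in $\langle D,\mathrm{Alt}(\Delta)\rangle$, we get $9\mid|G:D|$, a contradiction.

By duality, we may now assume that some 3-cycle $g\in A$ moves $L$. If $h$ is a 3-cycle or a double transposition, then $h$ commutes with $g$ or $gh$ has order at most 5. By Lemma 2.1(a), *all 3-cycles and double transpositions in $B$ lie in $B^{[1]}$.*

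*Step 2: the natural subgroup $A_{m-8}$ fixes a vertex.* Let $z=(12)(34)$ and $z'=(56)(78)$. We are done if $\mathrm{Fix}(z)$ or $\mathrm{Fix}\langle z,z'\rangle$ is a tree, since its centre is then fixed. We are also done if $z'$ acts trivially on $\mathrm{Fix}(z)$, since $A_{m-4}$ then does too.

Otherwise, $\mathrm{Fix}(z)$ has order $(s,t')$. If $n=8$, it is the double of a quadrangle of even order. Then $z'$ fixes a vertex of the quadrangle, and all neighbours of each such vertex, so it acts trivially. If $n=6$, Proposition 3.4 gives a chain of thick subhexagons of orders $(s,t')$ and $(s,t'')$. Then (P3) gives $t\ge s^3t''^4$, contrary to (P1).

*Step 3.* Call a maximal set Δ with $|\Delta|\ge3$ and $\mathrm{Alt}(\Delta)\le G_v$ a *block* of the vertex $v$. Each block of $L$ lies in a block of every point on $L$. The set of blocks of $x$ of size at least $m-8$ is not $G$-invariant. So each point $y$ on $L$ has a block $\Delta_y$ of size at least $m-8\ge6$ which is not a block of $L$.

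Call a triple *mixed* if it lies in no block of $L$. For $y\ne x$, Lemma 2.1(b) shows that every mixed triple in $\Delta_x$ meets every mixed triple $\tau\subseteq\Delta_y$ in exactly one letter.

It follows that $\Delta_x\setminus\tau$ lies in a block $\Delta'$ of $L$. Take $i\in\Delta_x\setminus\Delta'$. A second letter of $\tau\cap\Delta_x$, together with $i$ and a letter of $\Delta_x\setminus\tau$, would give a mixed triple meeting τ twice. So $\Delta_x=\Delta'\cup\{i\}$ and $\tau\cap\Delta_x=\{i\}$.

The mixed triples cover $\Delta_y$. Hence any two of the sets $\Delta_y$ meet exactly in the same letter $i$. Three of them give $m\ge1+3(m-9)$, so $m\le13$. ∎

**Proposition 5.2.** *$T\ne\mathrm L_2(q)$ for odd $q$.*

*Proof.* Here $q>13$. Let $q\equiv\epsilon\pmod4$, with $\epsilon=\pm1$. For an involution $z$, the group $C_T(z)$ is a maximal subgroup of $T$, dihedral of order $q-\epsilon$. Let $C_0$ be its cyclic subgroup of index 2.

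A Sylow 2-subgroup $S\ne1$ of $D_T$ is cyclic or dihedral. Let $W$ be its subgroup of order 2 if $S$ is cyclic, $S$ itself if it is a four-group, and its cyclic subgroup of order 4 otherwise. Take an involution $z\in W$. The group $W$ is weakly closed and has soluble normalizer. By Lemma 4.2 and Proposition 3.4, applied also inside $\mathrm{Fix}(z)$, either $\mathrm{Fix}(W)$ is a star, or it is an ordinary hexagon and $\mathrm{Fix}(z)$ is a full grid.

*The ordinary hexagon.* Here $N_G(W)$ cannot preserve the grid, so $W$ is a four-group. Each vertex of the hexagon is a branch vertex for exactly one involution of $W$. Let $z$ and $z'\ne z$ be these involutions for $x$ and $L$.

The normal subgroup $A^{[1]}\cap T$ of $A_T$ has twice odd order. By Dickson's list of subgroups, $A_T$ is dihedral. Either $A_T=W$, or its central involution lies in $A^{[1]}$; so $A_T$ centralizes $z$. Similarly $B_T$ centralizes $z'$, and so $D_T=W$.

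Each involution fixes $3\theta$ flags, so counting gives $\Phi=|z^T|=q(q+\epsilon)/2$. As $q$ divides one of $\Phi_{\pm u}$, we get $2q/(q+1)\le\Phi_u/\Phi_{-u}\le13/7$. So $q\le13$, a contradiction.

*The star.* We claim that $C_G(z)$ fixes a vertex. This is clear if $W$ is cyclic. Otherwise, by duality, $W$ fixes just one line. Suppose that $\mathrm{Fix}(z)$ is not a tree. Each of its flags is fixed by a four-group $\langle z,a\rangle$ that fixes no other line. For two flags on the same point, the product $aa'\in C_0$ fixes the point and moves both lines. Doing this at two collinear points contradicts Lemma 2.1(b). This proves the claim.

Choosing the duality afresh, we may assume that $B=C_G(z)$. Then lines correspond to involutions, and $|\mathcal L|=q(q+\epsilon)/2$. If $n=8$, choose $w$ with $p\nmid\Phi/\Phi_w$, where $p$ is the prime dividing $q$. Then $2\Phi/\Phi_w\le q+1\le(t+1)\Phi_w+1$, contrary to (1).

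Let $n=6$. The group $C_0$ has three orbits on the lines fixed by $z$, whereas a weak hexagon has lines at four distances from $L$. So $\mathrm{Fix}(z)$ is a tree with centre $L$. Counting its lines gives $(q-\epsilon)/2\le k$, where $k=t(s+1)$. Thus $|\mathcal L|\le(2k+1)(k+1)$. But $s,t\ge3$ gives $|\mathcal L|\ge\frac94k^2+3k+4$. ∎

## 6. The characteristic does not divide $st$

By the classification, $T$ is of Lie type over $\mathbb F_q$, where $q=p^f$. Let $Q$ be a Sylow $p$-subgroup of $D_T$, and let $U$ denote a Sylow $p$-subgroup of $T$. A *radical* is a subgroup $O_p(P)$, with $P$ a proper parabolic subgroup. A *root subgroup* is a $G$-conjugate of the centre of a long root group; it has order $q$.

We use the following standard facts; see [8, §2.8], [13, Chapters 2–3] and, for ${}^2F_4$, [22].

**(L1)** (Borel–Tits.) A nontrivial $p$-subgroup $R$ lies in $O_p(P)$ for a parabolic $P$ normalized by $N_G(R)$. If $R=O_p(N_T(R))$, then $R$ is a radical.

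**(L2)** For parabolics $P_1,P_2$, the group $(P_1\cap P_2)O_p(P_1)$ is parabolic, with $p$-core $(P_1\cap O_p(P_2))O_p(P_1)$. A radical contained in $U$ is normal in $U$ and contains $Z(U)$.

**(L3)** Suppose that $T\ne G_2(3^f),{}^2G_2(q)$. Two root subgroups generate a $p$-group of class at most 2, or else generate $\mathrm{SL}_2(q)$; for types ${}^2B_2$ and ${}^2F_4$, read $\mathrm{Sz}(q)$ instead. In the second case there is a bijection $g\mapsto h$ between their nonidentity elements with $ghg=hgh$, respectively $(gh)^5=1$.

**Lemma 6.1.** *If $H<T$ contains a radical, then $H$ contains an $N_G(H)$-invariant radical $R_H$. If $U\le H$, then $O^{p'}(P)\le H\le P$ for some parabolic $P$.*

*Proof.* Consider the subgroups $K$ that are normalized by some parabolic $P$, possibly $T$, with $O_p(P)\le K$. By (L2), this class is closed under joins. So it contains the subgroup $K$ generated by all radicals in $H$. Take $P=N_T(K)$ and $R_H=O_p(P)$. ∎

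**Lemma 6.2.** *Under the hypothesis of (L3), either every root subgroup in $A$ lies in $A^{[1]}$, or every root subgroup in $B$ lies in $B^{[1]}$.*

*Proof.* Otherwise there are root subgroups $Z\le A$ and $Z'\le B$, neither contained in $D$. Each has at least $q/2$ elements outside $D$. By (L3), some $g\in Z\setminus D$ and $h\in Z'\setminus D$ satisfy $[g,g^h]=1$, $ghg=hgh$ or $(gh)^5=1$. This contradicts Lemma 2.1(a). ∎

**Proposition 6.3.** *$p\nmid st$.*

*Proof.* Suppose that $p\mid s$. Then each point is fixed by a Sylow $p$-subgroup.

*Step 1: a Sylow $p$-subgroup fixes a line, and hence a flag.* Suppose not. Take distinct points $x,y$ on $L$. Identify Sylow subgroups with chambers of the building of $T$, and take a minimal gallery $U_0,\dots,U_k$ with $U_0\le T_x$ and $U_k\le T_y$.

The root group decomposition gives $U_j=(U_j\cap U_0)(U_j\cap U_k)$. By Lemma 2.1(c), exactly one factor moves $L$. It is the first for $j=0$ and the second for $j=k$. Choose $j$ so that it is the first for $j$ and the second for $j+1$. Then
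$$R=U_j\cap U_{j+1}=(U_{j+1}\cap U_0)(U_j\cap U_k)$$
fixes $L$. As $U_j\cap U_0$ normalizes $R$, the group $R$ fixes a second line through $x$, so it fixes $x$. Similarly it fixes $y$. Since $p\mid s$, it fixes $s_0+1\ge3$ points of $L$.

Put $\Lambda=O^{p'}(N_T(R))$ and $h=|U_j:R|$. Then $\Lambda/R$ has Lie rank one. The group Λ has $h+1$ Sylow $p$-subgroups, each transitive on the others, and $|\Lambda:U_j|<h^2$.

Each $R$-fixed point $v$ of $L$ is fixed by a Sylow subgroup $U_v$ of Λ. No Sylow subgroup fixes two of these points, and any two Sylow subgroups generate Λ. So the $U_v$ are unique and distinct.

For distinct such points $v,v',v''$, choose $g\in U_v$ with $U_{v'}^g=U_{v''}$. Then $v'^g=v''$, since otherwise $U_{v''}$ would fix the geodesic between these points, which contains $L$. So all $s_0+1$ points lie in $x^\Lambda$.

Consider the geometry with points $x^\Lambda$ and lines $L^\Lambda$. Each point lies on $t_0+1\ge2$ lines and is collinear with at least $|y^{U_x}|=h$ points. With $c=s_0t_0$, the girth gives
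$$|x^\Lambda|\ge(s_0+1)(1+c+c^2)\ge(c+s_0)^2\ge h^2,$$
a contradiction.

*Step 2.* So we may take $U\le D$. By Lemma 6.1, each vertex $v$ fixed by $U$ determines a set $I(v)$ of nodes of the Coxeter diagram, with $O^{p'}(P_{I(v)})\le T_v\le P_{I(v)}$. Choose representatives $n_i\in O^{p'}(P_{\{i\}})$ of the simple reflections that satisfy the braid relations. As $G=\langle A,B\rangle$, we have $I(x)\ne I(L)$.

Suppose that $I(x)\subset I(L)$. Then $U$ fixes all lines through $x$. For three such lines $L_k$, choose $j_k\in I(L_k)\setminus I(x)$. By the dual of Lemma 2.1(b), the three elements $n_{j_k}$ pairwise fail to commute. But the diagram has no triangles. The reverse inclusion is excluded dually.

So there are $i\in I(x)\setminus I(L)$ and $j\in I(L)\setminus I(x)$. Lemma 2.1(a) shows that their Coxeter label is at least $n$. Hence $T$ is of type $G_2$, ${}^3D_4$ or ${}^2F_4$, with $I(x)=\{i\}$ and $I(L)=\{j\}$.

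A second $U$-fixed line through $x$ would also be fixed by $n_j$, and then $n_j$ would fix $x$. So there is no such line, and dually. Thus $U$ fixes a unique flag. It follows that $T$ is flag-transitive, with $A_T=P_{\{i\}}$ and $B_T=P_{\{j\}}$. So Γ is classical, a contradiction. ∎

## 7. The subgroup $Q$

Since $p\nmid st$, a $p$-group fixing a flag fixes a weak subpolygon. Write $R_A$ and $R_B$ for the radicals that Lemma 6.1 attaches to $A_T$ and $B_T$.

**Lemma 7.1.** *If $D$ contains a radical, then $R_A$ or $R_B$ is not contained in $D$. In particular $p\mid\theta$.*

*Proof.* Otherwise $R_A\le A^{[1]}$ and $R_B\le B^{[1]}$, and both lie in $Q\le U$. Then $Z(U)\le R_A\cap R_B$ fixes a subpolygon of order $(s,t)$, which is absurd. ∎

**Lemma 7.2.** *Let $W\ne1$ be weakly closed in $Q$. Then $n=6$, and $\mathrm{Fix}(W)$ is one of the following:*

- *an ordinary hexagon, with $p\le3$;*
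- *the double of a plane of even order $k$, with $p=k^2+k+1$, on which its stabilizer induces a group of order $2p(k+1)$.*

*Proof.* Let $\bar G$ be the group induced by the stabilizer of $\mathrm{Fix}(W)$. By Lemma 4.2, it suffices to show that $O_p(\bar G)\ne1$. Suppose otherwise.

Let $R\ge W$ be a Sylow $p$-subgroup of the pointwise stabilizer of $\mathrm{Fix}(W)$ in $T$. By the Frattini argument, $N_G(R)$ induces $\bar G$. So $R=O_p(N_T(R))$, and $P=N_T(R)$ is parabolic.

Nonabelian composition factors of $\bar G$ therefore have characteristic $p$, while the parameters of $\mathrm{Fix}(W)$ are prime to $p$. The only possibilities are $G_2(2)'\cong\mathrm U_3(3)$ with $p=3$, and $\mathrm L_3(2)\cong\mathrm L_2(7)$ with $p=7$. For $p=2$ no case of Lemma 4.2 remains, so $p$ is odd.

By Lemma 7.1 we may assume that $R_B\not\le D$. Then $p\mid s+1$, which excludes ordinary polygons and the case $\mathrm L_3(2)$. By (L2), $R_B$ normalizes $R$. So it acts on $\mathrm{Fix}(W)$, fixing $L$ and moving $x$. Three cases remain.

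- In the case $\mathrm U_3(3)$, the group $R_B$ induces a radical of $\mathrm U_3(3)$, that is, a Sylow 3-subgroup. This fixes none of the 63 lines.
- In the Frobenius case of (P6), $O^{p'}(P)$ induces a nonabelian group of odd order. But odd-order quotients of $O^{p'}(P)/R$ are abelian.
- For the double of a quadrangle, $t\equiv1\pmod p$, so $R_A\le A^{[1]}$. Then $R_A$ fixes a thick suboctagon of order $(s',t)$, contrary to (P3). ∎

**Proposition 7.3.** *$p$ is odd.*

*Proof.* Let $p=2$. Then $Q\ne1$ by Proposition 3.4, and $\Sigma=\mathrm{Fix}(Q)$ is an ordinary hexagon.

By Proposition 3.4, any ordinary hexagon fixed by an involution $z$ contains a flag for which $z\notin A^{[1]}\cup B^{[1]}$. For this flag,
$$z^a\notin B\ \text{ and }\ z^b\notin A\qquad\text{for some }a\in A,\ b\in B.\tag{4}$$
If $q\le4$, take $z$ in a root subgroup. By (L3), $z^az^b$ has order at most 5, contrary to Lemma 2.1(a). So $q\ge8$.

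Choose $P$ for $Q$ as in (L1). The group $Y=Z(O_2(P))$ induces a normal 2-subgroup of the dihedral group of order 12 on Σ. So $|Y:Y\cap Q|\le2$, and elements of $Y\setminus Q$ fix no vertex of Σ.

Take a root subgroup $Z\le Y$, put $Z_0=Z\cap Q$, and apply (4) to an involution $z\in Z_0$ and a flag of Σ. By Lemma 6.2, $Z_0\ne Z$.

Suppose that $T$ is of type ${}^2B_2$ or ${}^2F_4$. Then $|G:T|$ is odd, so $N_T(Q)$ induces the whole dihedral group and contains an element of order 3. This forces $T={}^2F_4(q)$, with $P$ having Levi factor $\mathrm{GL}_2(q)$ and $Y$ its natural module. The element of order 3 is fixed-point-free on $Y$, so it normalizes no subgroup of index 2. This is a contradiction.

In the remaining types, suppose that two $A$-conjugates of $Z$ generate $\mathrm{SL}_2(q)$. By Dickson's list, so do the corresponding conjugates of $Z_0$, and then $Z\le A$, which is false. So the Baer–Suzuki theorem gives $Z_0\le O_2(A)$. Similarly $Z_0\le O_2(B)$.

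By (4), (L3) and Lemma 2.1(a), $\langle Z^a,Z^b\rangle\cong\mathrm{SL}_2(q)$. Since $Z_0^a\le O_2(A)$ and $Z_0^b\le O_2(B)$, it follows that $Z_0^a\cap B=Z_0^b\cap A=1$. By Lemma 2.1(a), the alternating words of length 6 in $Z_0^a\setminus\{1\}$ and $Z_0^b\setminus\{1\}$ that begin in $Z_0^a$ represent distinct elements. So $(q/2-1)^6\le q(q^2-1)$, which is false. ∎

**Proposition 7.4.** *If $Q\ne1$, then $\mathrm{Fix}(Q)$ is the double of a plane as in Lemma 7.2, and no root subgroup fixes a vertex.*

*Proof.* By Lemma 7.2, $p\nmid\theta$. So $D$ contains no radical, and a $p$-group fixing a vertex fixes a flag.

Suppose that (L3) applies and that a root subgroup $Z$ lies in $Q$. By Lemma 6.2 and duality, every root subgroup fixes all points of each line that it fixes. Let $W$ be generated by the root subgroups in $Q$. By Lemma 7.2, $\mathrm{Fix}(W)$ has order $(s,1)$ and $p=s^2+s+1$.

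Now $\mathrm{Fix}(Z)$ has order $(s,t')$, with $t'\equiv1\pmod p$ and $st'^2\le t\le s^3$. So $t'=1$ and $\mathrm{Fix}(Z)=\mathrm{Fix}(W)$. A Borel subgroup normalizing $Z$ thus acts on $\mathrm{Fix}(W)$. The kernel in its Sylow $p$-subgroup has index at most $p$ and is invariant under a Cartan subgroup. As $p\ge13$ and $T\ne\mathrm L_2(q)$, this kernel is a radical, a contradiction.

It remains to exclude $p=3$. Then $|\mathcal F|_3=3$, so $|U:Q|=3$ and $Z(U)\le[U,U]\le Q$. By the above, $T$ is $G_2(q)$ or ${}^2G_2(q)$. As $Q$ is not a radical, $U$ is the only Sylow subgroup containing it.

The non-parabolic maximal subgroups of these groups have index divisible by 9 [16]. So $A_T$ and $B_T$ lie in parabolics containing $U$. Hence $Z(U)\le O_3(A_T)\cap O_3(B_T)\le A^{[1]}\cap B^{[1]}$, which is absurd as in Lemma 7.1. ∎

## 8. An upper bound for $st$

Now $p$ is odd and $T\ne\mathrm L_2(q)$. Write $|T|_p=q^N$. For $T\ne{}^2G_2(q)$ and a root subgroup $Z$, the group $E=O_p(N_T(Z))$ has order $q^{1+2e}$, where $e$ is as follows. We write $\mathrm L^+=\mathrm L$ and $\mathrm L^-=\mathrm U$.

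| $T$ | $\mathrm L_d^\pm$ | $\mathrm{PSp}_{2d}$ | $\mathrm P\Omega_d$, $d\ge7$ | $G_2$ | ${}^3D_4$ | $F_4$ | $E_6^\pm$ | $E_7$ | $E_8$ |
|---|---|---|---|---|---|---|---|---|---|
| $e$ | $d-2$ | $d-1$ | $d-4$ | 2 | 4 | 7 | 10 | 16 | 28 |
| $N$ | $d(d-1)/2$ | $d^2$ | $\lfloor(d-1)^2/4\rfloor$ | 6 | 12 | 24 | 36 | 63 | 120 |

Always $N\ge3e$. Write $|T:N_T(Z)|=(q+1)\Psi$. The order formulas give $\Psi<1.7q^{2e}$, and $\Psi<1.2q^{2e}$ for $q\ge7$.

There are $q^{2e}\Psi$ subgroups $K\cong\mathrm{SL}_2(q)$ generated by opposite conjugates of $Z$. Fix one, take $y\in K$ of order 4, and put $z=y^2$, $\Gamma_1=\mathrm{Fix}(z)$ and $\Gamma_2=\mathrm{Fix}(y)$.

**Lemma 8.1.** *Suppose that $n=6$, $p\ge7$, and no root subgroup fixes a point. If $\Gamma_1$ is a tree or a grid, then $\Phi\mid q^{2e}\Psi$. Otherwise*
$$u^{9/2}<2.25\,q^{4e+2},\qquad\text{so}\qquad u<1.2\,q^{(8e+4)/9}.\tag{5}$$

*Proof.* In the first case, $C_G(z)$ fixes a vertex or preserves the set of $\theta$ middle flags of a full grid. So Φ divides $|z^G|$, which divides $q^{2e}\Psi$.

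Otherwise $\Gamma_1$ has order $(s_1,t_1)$, with $4\le s_1t_1\le u$. The simple group $K/\langle z\rangle$ acts faithfully on it. Apply Proposition 3.4 to $y$ on $\Gamma_1$, or Baer's theorem on involutions if $\Gamma_1$ is the double of a plane.

If $\Gamma_2$ has order $(s_2,t_2)$, then $s_2t_2\le\sqrt u$. So it has at most $\beta=2(\sqrt u+1)(u+\sqrt u+1)$ flags. Otherwise it has a canonical nonempty set of at most $2(u+1)\le\beta$ flags: those at the centre of a tree, the middle flags of a full grid, or those at the centre and axis of a homology.

The $G$-images of this set cover $\mathcal F$, and $\langle y\rangle$ has at most $q^{2e}\Psi\cdot q(q+1)/2<0.69q^{4e+2}$ conjugates. On the other hand, $\theta\ge(u+1)^2$ gives, for $u\ge4$,
$$\frac{|\mathcal F|}{\beta}\ge\frac{(u+1)(u^3+1)(u-\sqrt u+1)}{2(\sqrt u+1)}>0.31\,u^{9/2}.\qquad∎$$

## 9. The case $Q\ne1$

By Proposition 7.4 and duality, $\Pi=\mathrm{Fix}(Q)$ has order $(k,1)$, with $k$ even and $p=k^2+k+1$. There is no plane of order 6, so $p=7$ or $p\ge73$. We have $p\nmid\theta$, and $Q$ is a Sylow subgroup of $A_T$.

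Take $U\ge Q$ and $Z=Z(U)$. Then $Z$ induces the normal Singer group of order $p$ on Π, while $N_A(Q)$ induces a group of order 2.

The group $Q\cap A^{[1]}$ fixes a thick subhexagon of order $(s',t)$. So each of its conjugates in $Q$ lies in $A^{[1]}$, and it is weakly closed. By Lemma 7.2,
$$Q\cap A^{[1]}=1,\qquad\text{and hence}\qquad O_p(A_T)=1.\tag{6}$$

*Step 1: $q=p$.* Otherwise $Z_0=Z\cap Q\ne1$. By (6) and the Baer–Suzuki theorem, some $\langle Z_0,Z_0^a\rangle$ with $a\in A$ is not a $p$-group. By Dickson's list it is $\mathrm{SL}_2(q_0)$ for some $q_0$. So an element of $A_T$ acts on $Z\cong\mathbb F_q$ as multiplication by 4. By the Frattini argument, so does an element of $N_A(Q)$. But $N_A(Q)$ acts on $Z/Z_0$ as $\pm1$, a contradiction.

Thus $E$ is extraspecial, and its centre fixes no vertex. So its vertex stabilizers have order at most $p^e$, and
$$p^{e+1}\mid\Phi_w\quad\text{for some }w=\pm u.\tag{7}$$

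*Step 2: bounding the rank.* Root subgroups of $K$ fix no vertex, and $p\nmid s+1$. So $\Gamma_1$ is neither a tree nor a full grid, and (5) holds.

If $\Gamma_1$ is the double of a plane, that plane has square order $u$, and $p\mid u^2+u+1$. Then (7) gives $p^{e+1}\le u+\sqrt u+1$, contrary to (5). So $\Gamma_1$ is thick.

Suppose that $T$ appears in the following table. Then $C_T(K)$ has the indicated quasisimple factor. Its long root subgroups are root subgroups of $T$, and $e'$ denotes its value of $e$.

| $T$ | $\mathrm L_d^\pm$, $d\ge6$ | $\mathrm{PSp}_{2d}$, $d\ge4$ | $\mathrm P\Omega_d$, $d\ge10$ | $E_6^\pm$ | $E_7$ | $E_8$ |
|---|---|---|---|---|---|---|
| type of factor | $\mathrm L_{d-2}^\pm$ | $\mathrm{Sp}_{2d-2}$ | $\Omega_{d-4}$ | $\mathrm L_6^\pm$ | $\Omega_{12}^+$ | $E_7$ |
| $e'+1$ | $e-1$ | $e$ | $e-3$ | 5 | 9 | 17 |

The extraspecial subgroup of this factor acts on $\Gamma_2$ with all vertex orbits of length divisible by $p^{e'+1}$. In particular, $\Gamma_2$ is not a tree.

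If $\Gamma_2$ is a grid, then $p^{e'+1}$ divides $s_1+1$ and $t_1+1$. Otherwise $\Gamma_2$ has order $(s_2,t_2)$, where $v=s_2t_2\le\sqrt u$ is a square. Then $p^{e'+1}$ divides $\gcd(s_2+1,t_2+1)$ or one of $v\pm\sqrt v+1$. In both cases
$$p^{e'+1}\le u^{1/2}+u^{1/4}+1.$$
As $p^{e'+1}\ge343$, this gives $u^{1/2}>0.94p^{e'+1}$. Throughout the table $9(e'+1)\ge4e+3$, so $u^{9/2}>4p^{4e+2}$, contrary to (5).

The remaining groups are $\mathrm L_3^\pm$, $\mathrm L_4^\pm$, $\mathrm L_5^\pm$, $\mathrm{PSp}_4$, $\mathrm{PSp}_6$, $\Omega_7$, $\mathrm P\Omega_8^\pm$, $\Omega_9$, $G_2$, ${}^3D_4$ and $F_4$, all over $\mathbb F_p$.

*Step 3: $p\ge73$.* A cover of $T$ has a faithful module $V$ of dimension at most 26 in characteristic $p$, on which unipotent elements have Jordan blocks of size at most 17.

We use Guralnick's theorem [14, Theorem B] in the following form. A finite subgroup of $\mathrm{GL}(V)$ that is generated by $p$-elements and has trivial $p$-core, with $p\ge2\dim V+2$, is a central product of quasisimple groups of Lie type in characteristic $p$. By (6), this describes $A_0=O^{p'}(A_T)$.

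Let $H\le N_{A_0}(Q)$ be a Cartan subgroup. Since $Q$ is not a radical, $QZ=O_p(N_T(Q))$. The squares in $H$ centralize $QZ/Q$. By coprime action, they centralize some $g\in Z(QZ)\setminus Q$.

The group $A_0$ is generated by $Q$ and images $S$ of $\mathrm{SL}_2(p)$, one for each simple root, whose upper triangular subgroups lie in $QH$. Regard $g$ as a unipotent element of $\operatorname{End}V$. The $S$-module it generates is a quotient of the permutation module of $\mathrm{SL}_2(p)$ on the cosets of the subgroup of index 2 in a Borel subgroup. So its composition factors have dimension $1$, $(p+1)/2$ or $p$.

On each factor, a nonidentity unipotent element of $S$ acts as a single Jordan block. But Jordan blocks on $\operatorname{End}V$ have size at most $33<(p+1)/2$. So all the factors are trivial, and the perfect group $S$ centralizes $g$.

Thus $A_0$ centralizes $g$ and fixes every point of $x^{\langle g\rangle}$. As $g$ induces a Singer cycle on Π, one of these points is at distance 4 from $x$. So $A_0$ fixes a line through $x$, and $A_0\le A^{[1]}$. This contradicts (6).

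*Step 4: $p=7$.* We compare (5) with the smallest solutions of $w^2+w+1\equiv0\pmod{7^{e+1}}$.

| $e$ | strict upper bound on $u$ | smallest solutions $w$ |
|---|---|---|
| 1 | 17 | 18, −19 |
| 2 | 91 | 18, −19 |
| 3 | 512 | 1047, −1048 |
| 4 | 2882 | 1353, −1354 |
| 5 | 16300 | 34967, −34968 |
| 7 | 517000 | 2387947, −2387948 |

Only the four listed solutions with $e=2$ or $4$ are small enough. For these, $\Phi_{-w}$ is $307$, $3\cdot127$, $1829257$ or $3\cdot611557$. The prime divisors of $|G|$ lie in $\{2,3,5,7,13,19,43,181,1201\}$. None of them divides $307$, $127$, $1829257$ or $611557$. This contradicts $\Phi\mid|G|$.

## 10. The case $Q=1$

Now $q^N$ divides $\theta\Phi$.

### 10.1. Reduction to one arithmetic situation

The order formulas give $|G|<2fq^{3N-1}$ for $T=\mathrm L_3^\pm(q)$, where $q\ge5$, and $|G|<fq^{3N-2}$ otherwise. As $|D|$ is even, $|\mathcal F|<\frac29q^{3N}$. Since $|\mathcal F|>0.31\theta^3$, we get $q^N>\theta$.

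Each $\Phi_w$ is less than θ, so $p$ divides both θ and Φ. By duality, $p\mid s+1$ and $p\mid\Phi_w$ for some $w$.

Suppose that also $p\mid t+1$. Then $n=6$, $p=3$, $s,t\ge5$ and $q^N\le3\theta$. The integer $\Phi/3$ is prime to 6 and exceeds $q^{2N}/56$. But the part of $|G|$ prime to 6 is less than $q^{2N}/72$, because $8\mid|T|$. Hence $p\nmid t+1$. So $A_T$ is a $p'$-group, and Lemma 3.3 applies to every nonidentity $p$-element of $T$.

Let $p^a$ and $p^b$ be the $p$-parts of $s+1$ and $\Phi_w$, so that $q^N\le p^{a+b}$. The smaller of them divides
$$t(s+1)-\Phi_w=t-w-1,$$
which is nonzero because $t\mid w^2$. If $s+1>2u$, then $t<(u+1)/2$ and $|t-w-1|\le2u$. Since also $s+1\le\Phi_w$, we obtain
$$\min(p^a,p^b)\le2u,\qquad q^N\le2u\,\Phi_w.\tag{8}$$

### 10.2. Octagons

Let $n=8$. By Lemma 3.3, the odd number $\Phi/\Phi_w$ divides $(q^2-1)\Psi$, or $(q^3+1)(q-1)$ if $T={}^2G_2(q)$. Both numbers are divisible by 8. This gives $\Phi/\Phi_w\le0.15\,q^{4N/3}$, directly for $\mathrm L_3^\pm$ and ${}^2G_2$, and from $2e+2\le N$ for the other groups.

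Since $q^N\ge81$, (8) gives $st\ge18$. By (1) and (8),
$$\tfrac23u^4\le\Phi/\Phi_w\le0.15\left(\tfrac{25}{9}u^3\right)^{4/3}<0.6u^4,$$
a contradiction.

### 10.3. Hexagons with $T\ne\mathrm L_3^\pm(q)$

Now $n=6$. The prime $p$ divides $t^2-t+1$ but not $t+1$, so $p\ge7$. By (8), $u\ge6$, and $u\ge11$ if $N\ge4$. In particular $\Phi_u<1.4\Phi_{-u}$. The next two observations also apply to $\mathrm L_3^\pm(q)$.

First,
$$\Phi_w\ge3q^{2N/3}\qquad\text{if }3\mid N.\tag{9}$$
To see this, put $\rho=q^{N/3}$. If $\min(p^a,p^b)>\rho$, then $u\ge3.5\rho$ by (8), which suffices. Otherwise $p^a$ or $p^b$ is at least $\rho^2$. If $p^b\ge\rho^2$, then $\Phi_w$ is an odd multiple of $\rho^2$ and is not a square. If $p^a\ge\rho^2$, then $s\ge48$ and $t\ge4$, so $\Phi_w\ge3(s+1)$.

Second, $\Gamma_1$ is not a tree or a grid. Otherwise Lemma 8.1 gives $\Phi_{-w}\le\Psi$, so $\Phi_u<1.7q^{2e}$. This contradicts (9) if $N=3e$, and (8) if $N>3e$. So (5) holds.

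If $3N\ge8e+6$, then $N\ge9$ and (5) gives $u<0.78q^{N/3}$, contrary to (8). Apart from $\mathrm L_3^\pm$, this leaves $\mathrm P\Omega_8^\pm$, ${}^3D_4$, $\Omega_7$, $\mathrm{PSp}_4$, $G_2$ and $\mathrm L_4^\pm$.

For $\mathrm P\Omega_8^\pm$ and ${}^3D_4$, (5) gives $u<1.2q^4$, contrary to (9).

The group $\Omega_7(q)$ has unipotent classes of sizes $q^2(q^6-1)(q^2\pm1)/2$. So Lemma 3.3 gives $\Phi_{-w}\mid q^6-1$, again contrary to (9).

For the remaining three families, $N=2e+2$. Let $u_0\ge16$ be the bound on $u$ in (5). If $b<a$, then $s,t\le u^{3/2}$ gives
$$q^N\le(s+1)(t+u+1)\le1.4u_0^{5/2}<2.25\,q^{N-4/9}<q^N.$$
So $b\ge a$, and $p^b\ge q^N/(2u)$ by (8). Modulo $p^b$ we have $\Phi_{-w}\equiv-2w$ and $w^{-1}\equiv-w-1$.

*The groups $\mathrm{PSp}_4(q)$ and $G_2(q)$.* Lemma 3.3, applied to root elements, gives $q^N-1=J\Phi_{-w}$ for an integer $J$. By (5), $p^b<q^N$, so $p^b$ divides $2J+w+1$.

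If this integer is nonzero, then $q^N\le2u(2J+u+1)<0.4q^N+2u(u+1)$, contrary to (5). If it is zero, then $2q^N=1-w^3=(1-w)\Phi_w$. This is impossible, since $p\nmid1-w$ and $|1-w|>2$.

*The groups $\mathrm L_4^\epsilon(q)$.* Lemma 3.3 gives $(q^4-1)(q^3-\epsilon)=J\Phi_{-w}$ for an integer $J$. By (5), $p^b>q^3$, so $2J\equiv\epsilon(w+1)\pmod{q^3}$.

By (5) and (9), $\Phi_{-w}>2.9q^4$, so $2J<0.7q^3$. Also $u+1<0.27q^3$. Hence $2J=\epsilon(w+1)$, which gives
$$\epsilon(w^3-1)=2q^3(q^4-\epsilon q-1).$$
So $p^b=q^3$, a contradiction.

### 10.4. Hexagons with $T=\mathrm L_3^\pm(q)$

We have $t\ne s^3$, since $p\nmid t+1$. Also $s\ne t^3$, since otherwise $q^3\le(t^2-t+1)^2<\theta$. So $\Gamma_1$ is thick, by Proposition 3.4. By (5), $\Phi_w<q^3$, so $p$ divides $|B_T|$.

The group $T$ has 2-rank two, one class of involutions and one class of four-groups. The normalizer in $T$ of a four-group is a $p'$-group generated by involutions, and it is maximal in $T$ [3].

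Let $S$ be a Sylow 2-subgroup of $D_T$. If $S$ had a unique involution, $C_G(z)$ would be flag-transitive on $\Gamma_1$, contrary to Lemma 4.2(b). So $S$ contains a four-group $V$.

*Suppose that $O_2(A_T)=1$.* The $p'$-group $A_T$ embeds in $\mathrm{PGL}_3(\mathbb C)$. Reducible and monomial subgroups containing a four-group have nontrivial 2-core, and the Hessian groups contain no four-group. So $A_T$ is $A_5$, $\mathrm L_3(2)$ or $A_6$, and $S$ is dihedral of order 4 or 8. Since $16\mid|T|$, the parameters $s,t$ are not both even.

Let $W=S$ if $|S|=4$, and otherwise let $W$ be the cyclic subgroup of order 4. Then $W$ is weakly closed and has soluble normalizer. By Lemma 4.2, $\mathrm{Fix}(W)$ is a star, an ordinary hexagon, or the double of a plane of even order. Proposition 3.4, applied inside the thick hexagon fixed by an involution of $W$, excludes all three.

*Suppose that $O_2(A_T)\ne1$.* The group $\Omega_1(Z(O_2(A_T)))$ is conjugate into $V$, so its fixed subgraph is connected and contains a flag. It therefore fixes a line through $x$. Being normal in $A$, it lies in $A^{[1]}$. Hence every involution of $T$ fixes all lines through each of its fixed points.

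The group $V$ acts nontrivially on the subhexagon fixed by one of its involutions, because it does not centralize the corresponding $K/\langle z\rangle$. If $\mathrm{Fix}(V)$ were a weak subhexagon, two applications of (P3) would give $s\ge t^3$, which we have excluded. So $\mathrm{Fix}(V)$ is a tree, and $N_T(V)$ fixes a vertex.

Since $N_T(V)$ is generated by involutions, it fixes a line. By maximality it is the full stabilizer of that line in $T$. This contradicts $p\mid|B_T|$.

So no counterexample exists, and the Theorem is proved. ∎
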